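\documentclass[11pt, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\age}{age}
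\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Algebraic Weil classes from reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Weil classes are algebraic along a hypersurface in each sixteen-dimensional moduli space of split abelian eightfolds of Weil type for $\bQ(\sqrt{-1})$. The Hodge conjecture follows for all powers of a very general member of this hypersurface. For $\bQ(\sqrt{-3})$, we prove that the Weil classes on $A \times E^9$ are algebraic for every abelian variety $A$ of signature $(1,10)$. In both cases, we realize the abelian varieties as Prym varieties for a finite reflection group extended by scalars.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K \subset \bC$ be an imaginary quadratic field which acts, up to isogeny, on a complex abelian variety $A$. Then $\rH^1(A,\bC) = M \oplus \overline{M}$, where $K$ acts on $M$ through the given embedding. The \emph{signature} of $A$ is the pair $(\dim M^{1,0}, \dim M^{0,1})$. If it equals $(n,n)$, then $A$ is of \emph{Weil type}, and the rational classes in
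\begin{equation*}
\textstyle \bigwedge^{2n} M \oplus \bigwedge^{2n} \overline{M} \subset \rH^{2n}(A, \bC)
\end{equation*}
are Hodge classes, called \emph{Weil classes} \cite{weil}. A compatible polarization makes $\rH^1(A,\bQ)$ a Hermitian space over $K$, and $A$ is \emph{split} if this space has a totally isotropic subspace of dimension $n$. Polarized abelian varieties of Weil type have $n^2$ moduli. Markman \cite{markman} proved that the Weil classes are algebraic on all fourfolds and on all split sixfolds.

This paper constructs algebraic Weil classes in higher dimensions. Our first result concerns split eightfolds.

\begin{theorem}
\label{theorem-gaussian}
Let $K = \bQ(\sqrt{-1})$, let $n \geq 4$, and let $S$ be a connected moduli space of split polarized abelian $2n$-folds of Weil type for $K$, with level structure. Then there is an irreducible closed subvariety $Z \subset S$ of dimension $2n+7$ such that the Weil classes on $A_z$ are algebraic for every $z \in Z$. If $n = 4$, so that $Z$ is a hypersurface, then:
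\begin{enumerate}
\item \label{gaussian-powers} For very general $z \in Z$, the Hodge group of $A_z$ is the full special unitary group, and the Hodge conjecture holds for all powers of $A_z$.
\item \label{gaussian-curves} Every curve in $S$ contains an analytically dense set of points at which the Weil classes are algebraic.
\end{enumerate}
\end{theorem}

This falls one dimension short of the whole moduli space. We do not prove that the Weil classes are algebraic on a very general split eightfold.

Our second result does cover a whole period domain. It is the ten-dimensional ball which also uniformizes the moduli of cubic threefolds \cite{ACT}.

\begin{theorem}
\label{theorem-eisenstein}
Let $K = \bQ(\sqrt{-3})$. Let $A$ be any abelian variety with a $K$-action of signature $(1,10)$, and let $E$ be an elliptic curve with a $K$-action of signature $(1,0)$. Then:
\begin{enumerate}
\item The Weil classes on $A \times E^9$ are algebraic.
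\item If $A$ is very general, the Hodge conjecture holds for $A^a \times E^b$ for all $a,b \geq 0$.
\end{enumerate}
\end{theorem}

A curve with an action of a finite group $G$, together with a representation of $G$ over $K$, determines a Prym variety with a $K$-action. We show in Theorem~\ref{theorem-determinant} that its Weil classes are algebraic whenever the ramification points come in opposite pairs. The cycles therefore deform as far as the curve deforms equivariantly, and the problem is to find groups for which the period map has large rank. For Theorem~\ref{theorem-gaussian} we use the Weyl group of $E_8$ extended by $\sqrt{-1}$. For Theorem~\ref{theorem-eisenstein} we use a group generated by reflections of order three in $\bC^4$.

\subsection{Relation to earlier work}
The closest predecessor is Schoen's construction \cite{schoen} of cycles on Prym varieties of cyclic covers. It gave the split sixfolds for $\bQ(\sqrt{-3})$ \cite{schoen-addendum} and, in the hands of Koike \cite{koike}, for $\bQ(\sqrt{-1})$. Cyclic covers of degree four with a Prym variety of dimension $2n$ have at most $3n$ moduli. For $n = 4, 5, 6$ this is $12, 15, 18$, against $15, 17, 19$ in Theorem~\ref{theorem-gaussian}. In signature $(1,q)$ for $\bQ(\sqrt{-3})$, cyclic covers of degree three or six stop at $q = 9$, which is the largest ball of Deligne and Mostow \cite{DM}.

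The Hodge conjecture has recently been proved for CM abelian varieties \cite{openai-CM}, and for powers of generic Jacobians of abelian covers and their products with CM abelian varieties \cite{openai-covers}. A proof for the Weil classes on all split eightfolds was announced in \cite{openai-eightfolds}, but that preprint has been withdrawn (see \cite[\S8.1.4]{xie}). We use none of these three preprints.

Several of our techniques are borrowed. The cycle in Lemma~\ref{lemma-etale} is Schoen's. Brauer induction is the classical way to reduce statements about determinants of cohomology to rank one \cite{deligne}. Prym varieties for Weyl groups go back to Kanev \cite{kanev}. The degeneration in Construction~\ref{construction-tree} is modeled on the one by which Alexeev, Donagi, Farkas, Izadi, and Ortega \cite{ADFIO} showed that $W(E_6)$-covers dominate the moduli of principally polarized abelian sixfolds.

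\subsection{Organization of the paper}
Section~\ref{section-abelian} collects facts about cycles and periods of abelian varieties. Section~\ref{section-prym} introduces Prym varieties and their degenerations, and \S\ref{section-determinant} constructs the cycles. The two families of covers are built in \S\ref{section-families}, where we compute the ranks of their period maps. The main theorems are deduced in \S\ref{section-proofs}.

\subsection{Conventions}
We work over $\bC$. A complex cohomology class is \emph{algebraic} if it lies in the complex span of the cycle classes. For rational classes this is the usual notion. Isogenies preserve algebraicity, and we often specify abelian varieties only up to isogeny. Given $K$, we write $E$ for an elliptic curve of signature $(1,0)$ and set $\ell = \rH^{1,0}(E)$.

\section{Abelian varieties}
\label{section-abelian}

\subsection{Determinants}
A \emph{summand} of an abelian variety $B$ is the image $N \subset \rH^1(B,\bC)$ of an idempotent in $\End(B) \otimes \bC$. A morphism between summands of $B'$ and $B$ is a linear map induced by an element of $\Hom(B,B') \otimes \bC$. By Poincar\'e reducibility, a bijective morphism is an isomorphism. We set
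\begin{equation*}
\textstyle \det N = \bigwedge^{\dim N} N \subset \rH^{\dim N}(B,\bC).
\end{equation*}
For example, $\det \rH^1(B,\bC)$ is algebraic. The Weil classes on an abelian variety of Weil type are algebraic if and only if $\det M$ is.

\begin{lemma}
\label{lemma-formal}
\begin{enumerate}
\item \label{formal-pullback} For $f \in \Hom(B,B') \otimes \bC$, the algebra map $\rH^*(B',\bC) \to \rH^*(B,\bC)$ which extends $f^*$ on $\rH^1$ preserves algebraic classes. In particular, whether $\det N$ is algebraic depends only on the isomorphism class of $N$.
\item \label{formal-cancel} If two of the summands $N$, $N'$, $N \oplus N'$ have algebraic determinant, then so does the third.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of a fixed class depends polynomially on $f$, and $\Hom(B,B')$ is Zariski dense in $\Hom(B,B') \otimes \bC$. This gives~\eqref{formal-pullback}.

If $w$ and $w'$ span $\det N$ and $\det N'$, then $w \boxtimes w'$ spans $\det(N \oplus N')$ on $B \times B'$. It is algebraic if $w$ and $w'$ are. Suppose instead that $w \boxtimes w'$ and $w'$ are algebraic. Homological and numerical equivalence agree on $B'$ \cite{lieberman}, so there is an algebraic class $w''$ with $\int_{B'} w'w'' = 1$. Then $w$ is the pushforward of the algebraic class $w \boxtimes w'w''$.
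\end{proof}

\begin{lemma}
\label{lemma-spreading}
Consider a holomorphic family of polarized abelian varieties over a connected and simply connected complex manifold $T$, and a flat family of classes $w_t$. If $w_t$ is algebraic on a nonempty open subset of $T$, then it is algebraic for all $t$.
\end{lemma}

\begin{proof}
The relative Hilbert spaces of finite tuples of subschemes have countably many connected components, each proper over $T$. Over such a component the cycle classes are flat, so $w$ lies in their span either everywhere or nowhere. Hence the set where $w_t$ is algebraic is a countable union of closed analytic subsets. By Baire's theorem, one of them is $T$.
\end{proof}

In the same way, the locus in an algebraic family where the Weil classes are algebraic is a countable union of closed subvarieties.

\subsection{Period domains}
We refer to \cite{vangeemen} for background. An abelian variety $A$ with a $K$-action of signature $(p,q)$ has a polarization whose Rosati involution induces conjugation on $K$. This makes $H = \rH^1(A,\bQ)$ a Hermitian $K$-space. We choose the sign so that $M^{1,0}$ is a maximal positive subspace of $M = H \otimes_K \bC$, with orthogonal complement $M^{0,1}$.

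The maximal positive subspaces of $M$ form a contractible domain $\cD(H)$ of dimension $pq$. A lattice in $H$ gives a holomorphic family of polarized abelian varieties over $\cD(H)$. Up to isogeny, this family depends only on $H$ up to isometry and positive rational scaling. The moduli space $S$ of Theorem~\ref{theorem-gaussian} is the quotient of $\cD(H)$ by a torsion-free congruence subgroup, where $H$ is the split Hermitian space of dimension $2n$. This space is unique up to isometry.

\begin{lemma}
\label{lemma-generic}
Let $p, q \geq 1$, and let $Z \subset \cD(H)$ be a connected locally closed complex submanifold. Assume that $Z$ is open, or that $p = q = 4$ and $Z$ has codimension one. Then the Hodge group at a very general point of $Z$ contains $\SU(H)$.
\end{lemma}

\begin{proof}
Let $\mathfrak{g} \subset \End(M)$ be the complexified Lie algebra of the Hodge group at a very general point. The Hodge tensors at this point stay Hodge along $Z$, so the tangent space of $Z$ lies in
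\begin{equation*}
\mathfrak{p} = \mathfrak{g} \cap \Hom(M^{1,0}, M^{0,1}).
\end{equation*}
The algebra $\mathfrak{g}$ is stable under taking adjoints, and $\Hom(M^{1,0},M^{0,1})$ together with its adjoint generates $\mathfrak{sl}(M)$. So it suffices to rule out that $p = q = 4$ and $\mathfrak{p}$ is a hyperplane.

In that case, the singular value decomposition gives orthonormal bases in which $\mathfrak{p}$ is orthogonal to a diagonal matrix. Thus $\mathfrak{p}$ contains the elementary matrices $\epsilon_{jk}$ for $j \neq k$. It is also closed under $(x,y,z) \mapsto xy^*z + zy^*x$, which up to sign is a double bracket. For distinct $j,k,l$, this operation sends $(\epsilon_{jk}, \epsilon_{lk}, \epsilon_{lj})$ to $\epsilon_{jj}$. Hence $\mathfrak{p}$ contains all matrices, a contradiction.
\end{proof}

\begin{lemma}
\label{lemma-powers}
Let $A$ have signature $(p,q)$ with $p \leq q$. Assume that its Hodge group contains $\SU(H)$ and that $\det(M \oplus \ell^{\oplus (q-p)})$ is algebraic. Then the Hodge conjecture holds for all $A^a \times E^b$.
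\end{lemma}

\begin{proof}
The derived subgroup of the Hodge group of $A \times E$ is $\SU(H)$, acting trivially on $\rH^1(E)$. So the Hodge classes are invariant under $\mathrm{SL}(M)$. By the first fundamental theorem of invariant theory, the algebra of invariants is generated by $\rH^1(E^b,\bC)$ and by the images of the polarization, $\det M$, and $\det \overline{M}$ under the maps of Lemma~\ref{lemma-formal}\eqref{formal-pullback}. It is therefore spanned by products of an algebraic class with the image of $\det N$, where
\begin{equation*}
N = M^{\oplus x} \oplus \overline{M}^{\oplus y} \oplus \ell^{\oplus u} \oplus \overline{\ell}^{\oplus v}.
\end{equation*}
These products may be taken of pure Hodge type, and the type is of the form $(k,k)$ exactly when $u - v = (x-y)(q-p)$. In that case $N$ is a direct sum of copies of $\rH^1(A,\bC)$, of $\rH^1(E,\bC)$, and of $M \oplus \ell^{\oplus(q-p)}$ or its conjugate. So $\det N$ is algebraic.
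\end{proof}

\section{Prym varieties}
\label{section-prym}

Let $G$ be a finite group.

\begin{definition}
A \emph{$G$-curve} is a projective nodal curve $C$, not necessarily connected, with a $G$-action which is free on a dense open subset. We require that the stabilizer of each node preserves the two branches and acts on their tangent lines by inverse characters.
\end{definition}

Mark the smooth points of $C$ with nontrivial stabilizer, and if necessary some free orbits, so that $C$ becomes stable. The fixed locus of $G$ in the Kuranishi space is a polydisc $\Delta$, which we call the \emph{deformation space} of $C$. It carries a family of $G$-curves $C_s$ which is versal at every point. Each orbit of nodes persists along a coordinate hyperplane, so the general fiber is smooth \cite{ACV}.

For a complex representation $V$ of $G$, set
\begin{equation*}
M(C,V) = (\rH^1(C,\bC) \otimes V)^G.
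\end{equation*}
If $C$ is smooth, this is a summand of a power of $\Jac(C)$. If moreover $V$ is a rational representation, the \emph{Prym variety} $A(C,V)$ is defined by
\begin{equation*}
\rH^1(A(C,V),\bQ) = (\rH^1(C,\bQ) \otimes_{\bQ} V)^G.
\end{equation*}
It is polarized by the cup product and an invariant inner product on $V$. When $V$ is a representation over $K$, we use the real part of an invariant positive Hermitian form. Then $A(C,V)$ has a compatible $K$-action, with $M = M(C, V_{\bC})$ for $V_{\bC} = V \otimes_K \bC$.

\begin{lemma}
\label{lemma-extension}
Let $V$ be a rational representation such that $V^{G_x} = 0$ for the stabilizer $G_x$ of every node of $C$. Then the Prym varieties of the smooth fibers extend to a holomorphic family of polarized abelian varieties over $\Delta$. Its fiber at $s$ is isogenous to the Prym variety of the normalization of $C_s$.
\end{lemma}

\begin{proof}
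Let $\widetilde{C}$ be the normalization of $C$, and let $C_s$ be a smooth fiber. The kernels and cokernels of
\begin{equation*}
\rH^1(\widetilde{C},\bQ) \longleftarrow \rH^1(C,\bQ) \longrightarrow \rH^1(C_s,\bQ)
\end{equation*}
are subquotients of the permutation representation on the nodes. By hypothesis, the exact functor $(- \otimes V)^G$ kills this representation, so it makes both maps isomorphisms. Hence the monodromy on the cohomology of the Prym varieties is trivial. The period map then extends holomorphically, and its value at the origin is the limit Hodge structure \cite{schmid}. Both maps above are morphisms of mixed Hodge structures, which identifies this limit. The same argument applies at the other nodal fibers.
\end{proof}

Now let $V$ be a representation over $K$. For any $G$-curve $C$ there is a multiplication map
\begin{equation*}
m_C \colon \rH^0(C, \omega_C \otimes V_{\bC})^G \otimes \rH^0(C, \omega_C \otimes V_{\bC}^{\vee})^G \to \rH^0(C, \omega_C^{\otimes 2})^G.
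\end{equation*}

\begin{lemma}
\label{lemma-rank}
Let $C_s$ be a smooth fiber sufficiently close to $C$. The signature of $A(C_s,V)$ is given by the dimensions of the two tensor factors in the source of $m_C$. The rank at $s$ of the local period map to $\cD(H)$ is at least the rank of $m_C$.
\end{lemma}

\begin{proof}
For a smooth fiber, the two factors are $M^{1,0}$ and the dual of $M^{0,1}$. The derivative of the period map of a curve is cup product with the Kodaira--Spencer class. By versality, these classes fill out $\rH^1(C_s, T_{C_s})^G$. So by Serre duality the period map has the same rank as $m_{C_s}$. The two factors form vector bundles over $\Delta$, because the Hodge bundle commutes with base change. Finally, products of sections which are linearly independent on $C$ remain so on nearby fibers.
\end{proof}

\section{Algebraicity of determinants}
\label{section-determinant}

\begin{definition}
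A smooth $G$-curve is \emph{balanced} if its points with nontrivial stabilizer form a disjoint union $P \sqcup P'$ of $G$-stable sets, with an equivariant bijection $P \to P'$, $x \mapsto x'$, such that $G_x$ acts on the tangent lines at $x$ and $x'$ by inverse characters.
\end{definition}

\begin{theorem}
\label{theorem-determinant}
If $C$ is a balanced $G$-curve, then $\det M(C,V)$ is algebraic for every complex representation $V$ of $G$.
\end{theorem}

The following special case is due to Schoen \cite{schoen}. We recall the argument.

\begin{lemma}
\label{lemma-etale}
Let a cyclic group $G$ act freely on a smooth projective curve $X$, and let $\chi$ be a character of $G$. Then $\det M(X,\chi)$ is algebraic.
\end{lemma}

\begin{proof}
We may assume that $Y = X/G$ is connected, say of genus $g$. The eigenspace $N = M(X,\chi) \subset \rH^1(X,\bC)$ is the first cohomology of a rank one local system on $Y$. If this local system is trivial, then $N \cong \rH^1(Y,\bC)$ and we are done. Otherwise the corresponding eigenspaces in $\rH^0(X)$ and $\rH^2(X)$ vanish, and $d = \dim N = 2g-2$. We may assume $g \geq 2$.

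Let $G_0$ be the kernel of the product map $G^d \to G$. Then
\begin{equation*}
X' = X^d/(G_0 \rtimes \mathfrak{S}_d) \to \Sym^d Y
\end{equation*}
is a $G$-torsor. Indeed, if an element of $G^d \rtimes \mathfrak{S}_d$ fixes a point of $X^d$, then the product of its entries along each cycle of the permutation fixes a point of $X$, and so is trivial.

The canonical system $P \cong \bP^{g-1} \subset \Sym^d Y$ is simply connected. Its preimage in $X'$ is thus a disjoint union of copies $P_a$, $a \in G$. The normal bundle of $P$ is the kernel of the surjection $\rH^1(Y,\cO_Y) \otimes \cO_P \to \cO_P(1)$, so $P$ has self-intersection $(-1)^{g-1}$. Hence the projection of $[P_1]$ to any eigenspace of $G$ is nonzero, as it pairs nontrivially with $[P_1]$.

Take the projection for the character by which $G$ acts on $N$, and pull it back to $X^d$. By the K\"unneth formula, we get a nonzero algebraic class in $N^{\otimes d}$. It is invariant under $\mathfrak{S}_d$, so it is an alternating tensor, since $N$ has odd degree. The isomorphism $\rH^1(X) \cong \rH^1(\Jac X)$ is induced by a divisor class on $X \times \Jac X$. We use it to move our class to $(\Jac X)^d$, and then restrict to the diagonal. The result is an algebraic generator of $\det N$.
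\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-determinant}]
By Brauer's theorem, there are subgroups $G_i, G'_j \subset G$ with one-dimensional characters $\chi_i, \chi'_j$ such that
\begin{equation*}
\textstyle V \oplus \bigoplus_i \Ind_{G_i}^G \chi_i \cong \bigoplus_j \Ind_{G'_j}^G \chi'_j.
\end{equation*}
Frobenius reciprocity gives isomorphisms of summands $M(C, \Ind \chi) \cong M(C,\chi)$, and $C$ is balanced for each subgroup of $G$. By Lemma~\ref{lemma-formal}, we may therefore assume that $V = \chi$ is one-dimensional.

The quotient $X = C/\ker\chi$ is balanced for $G/\ker\chi$. To see this, note that the tangent lines at the images of $x$ and $x'$ are the same tensor power of the tangent lines at $x$ and $x'$. So we may assume that $C = X$, that $G$ is cyclic, and that $\chi$ is faithful.

Glue each $x \in P$ to $x' \in P'$. This gives a $G$-curve $X_0$ with normalization $X$, and $G$ acts freely on the smooth fibers $X_s$ over its deformation space. The sum of the faithful characters of $G$ is a rational representation in which no nontrivial subgroup has invariants. Lemma~\ref{lemma-extension} thus gives a family of abelian varieties over the whole deformation space, in which the lines $\det M(X_s,\chi)$ specialize to $\det M(X,\chi)$. We conclude by Lemmas~\ref{lemma-etale} and~\ref{lemma-spreading}.
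\end{proof}

\section{Covers with reflection monodromy}
\label{section-families}

\subsection{The Gaussian family}
In this subsection $K = \bQ(\sqrt{-1})$.

\begin{proposition}
\label{proposition-gaussian}
For each $n \geq 4$ there are a finite group $G \subset \GL_8(K)$ and a family of balanced $G$-curves whose Prym varieties for $V = K^8$ are split of signature $(n,n)$, and whose period map has rank at least $2n+7$ at some point.
\end{proposition}

We obtain the family by smoothing a curve with rational components.

\begin{construction}
\label{construction-tree}
Let $V$ be a unitary representation of $G$ over $K$. Let $\sigma_0, \dots, \sigma_m \in G$ be involutions, with $(-1)$-eigenspaces $L_j \subset V_{\bC}$. Fix a tree whose leaves are labeled $0, \dots, m$ and whose other vertices are trivalent.

To each trivalent vertex we assign $G \times \bP^1$, with three points of $\bP^1$ matched with the three edges. To the leaf $j$ we assign $G \times_{\langle \sigma_j \rangle} \bP^1$, where $\sigma_j$ acts by $z \mapsto -z$, with the point $z=1$ matched with the edge. The two ends of an edge then determine two free $G$-orbits with base points. Gluing these orbits for every edge gives a $G$-curve $C$.
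\end{construction}

In this situation, set
\begin{equation*}
\textstyle R = \{ (r_j) \in \bigoplus_j L_j : \sum_j r_j = 0 \}.
\end{equation*}
For an edge $e$, let $r_e$ be the sum of the $r_j$ over the leaves on one side of $e$. The Hermitian form $|r_e|^2$ on $R$ does not depend on the side.

\begin{lemma}
\label{lemma-tree}
Let $n = \dim R$. A smooth fiber $C_s$ close to $C$ is balanced, and $A(C_s,V)$ is split of signature $(n,n)$. The rank of the period map at $s$ is at least the dimension of the real span of the forms $|r_e|^2$.
\end{lemma}

\begin{proof}
The points of $C_s$ with nontrivial stabilizer are the deformations of the orbits of $0$ and $\infty$ on the leaves. Their stabilizers have order two, so pairing $0$ with $\infty$ shows that $C_s$ is balanced.

A section of $\omega_C$ is determined by its residues at the nodes, since all components are rational. On the line of the leaf $j$, an invariant section of $\omega_C \otimes V_{\bC}$ has residues $r_j$ and $\sigma_j r_j$ at $z = \pm 1$. These sum to zero exactly when $r_j \in L_j$. The residue theorem at the trivalent vertices then gives
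\begin{equation*}
\rH^0(C, \omega_C \otimes V_{\bC})^G \cong R,
\end{equation*}
where the residue at the edge $e$ is $\pm r_e$. Likewise $\rH^0(C, \omega_C \otimes V_{\bC}^{\vee})^G \cong \overline{R}$. At a node over $e$ with local coordinate $z$, the coefficient of $(dz/z)^2$ in $m_C(r \otimes \overline{r'})$ is $\langle r_e, r'_e \rangle$. The claims about the signature and the rank now follow from Lemma~\ref{lemma-rank}.

Let $\Gamma$ be the dual graph of $C$. Then $\rH^1(\Gamma,\bQ)$ embeds equivariantly in $\rH^1(C_s,\bQ)$, and the cup product vanishes on it. So $(\rH^1(\Gamma,\bQ) \otimes_{\bQ} V)^G$ is a totally isotropic $K$-subspace of $H$. It has dimension $n$, because $\rH^1(\Gamma,\bC) \cong \rH_1(\Gamma,\bC) \cong \rH^0(C,\omega_C)$ as representations of $G$.
\end{proof}

Next we choose the involutions. Write Euclidean $\bR^8$ as an orthogonal sum $\bR^4 \oplus J\bR^4$, where $J$ is an isometry with $J^2 = -1$. Let $f_1, \dots, f_4$ be the standard basis of $\bR^4$, and consider the second orthonormal basis
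\begin{align*}
\eta_1 &= \tfrac12(1,1,1,1), & \eta_2 &= \tfrac12(1,-1,1,-1), \\
\eta_3 &= \tfrac12(-1,-1,1,1), & \eta_4 &= \tfrac12(1,-1,-1,1).
\end{align*}
Set
\begin{equation*}
(e_1, \dots, e_8) = (f_1,\, f_2,\, f_3,\, J\eta_1,\, J\eta_2,\, J\eta_3,\, f_4,\, J\eta_4).
\end{equation*}
The vectors $\alpha_j = e_j - e_{j+1}$ for $1 \leq j \leq 7$ and $\alpha_8 = e_7 + e_8$ are simple roots of type $D_8$. On $V = K^8$, let $\sigma_j$ be the reflection in $\alpha_j$ for $1 \leq j \leq 8$, and let $\sigma_0 = \sqrt{-1}\,J$. These are unitary involutions, and $\dim L_0 = 4$. Let $G$ be the group they generate.

\begin{lemma}
The group $G$ is finite.
\end{lemma}

\begin{proof}
Let $D_4 \subset \bZ^4$ be the lattice of vectors with even coordinate sum. In $D_4^{\vee}/D_4 \cong (\bZ/2)^2$, the $f_a$ all lie in one nonzero class and the $\eta_c$ all lie in another. Let $\tau$ be the automorphism which exchanges these two classes, and set
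\begin{equation*}
\Lambda = \{ x + Jy : x, y \in D_4^{\vee},\ [y] = \tau[x] \}.
\end{equation*}
A vector of $D_4^{\vee}$ has even norm if it lies in $D_4$ and odd norm otherwise, so $\Lambda$ is an even lattice. (It is the lattice $E_8$.) It is stable under $J$, and it contains the roots $\alpha_j$. Hence $G$ lies in the finite group generated by the isometries of $\Lambda$ and the scalar $\sqrt{-1}$.
\end{proof}

We use the tree whose fifteen edges cut off the sets of leaves $\{j\}$ for $0 \leq j \leq 8$ and $\{1, \dots, k\}$ for $2 \leq k \leq 7$.

\begin{lemma}
\label{lemma-fifteen}
For these choices $\dim R = 4$, and the fifteen forms $|r_e|^2$ are linearly independent.
\end{lemma}

\begin{proof}
Since the $\alpha_j$ form a basis, $r \mapsto v = r_1 + \dots + r_8$ identifies $R$ with $L_0$. We have $r_j = c_j \alpha_j$ with $c_j = (\varpi_j, v)$. Here the inner product is extended bilinearly, and
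\begin{equation*}
\varpi_j = e_1 + \dots + e_j \quad (j \leq 6), \qquad 2\varpi_7 = \varpi_6 + e_7 - e_8, \qquad 2\varpi_8 = \varpi_6 + e_7 + e_8.
\end{equation*}
Each $\alpha_k$ with $k \geq 2$ is adjacent in the Dynkin diagram to exactly one earlier root. So the forms $|r_e|^2$ have the same span as the forms $\re(c_j \overline{c_k})$, where $j$ and $k$ are equal or adjacent.

The map $x \mapsto (x,-)$ identifies $\bR^8$ with $L_0^{\vee}$, and takes $J$ to multiplication by $-\sqrt{-1}$. The dual of the $16$-dimensional space of Hermitian forms on $L_0$ is thereby identified with the space of $J$-invariant symmetric bilinear forms $\beta$ on $\bR^8$. The value of $\beta$ on $\re(c_j\overline{c_k})$ is $\beta(\varpi_j,\varpi_k)$. We must show that the $\beta$ which kill our forms make up a space of dimension at most one. Such a $\beta$ satisfies
\begin{gather}
\label{eq-diagonal}
\beta(e_j,e_j) = 0 \quad (j \leq 6), \qquad \beta(e_7,e_7) + \beta(e_8,e_8) = 0, \\
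\label{eq-chain}
\beta(\varpi_{j-1},e_j) = 0 \quad (2 \leq j \leq 6), \\
\label{eq-end}
\beta(\varpi_6,e_8) = 0, \qquad \beta(\varpi_6,e_7) = 0, \qquad \beta(e_7,e_8) = 0.
\end{gather}
For $x,y \in \bR^4$ write $Q(x,y) = \beta(x,y) = \beta(Jx,Jy)$ and $\Omega(x,y) = \beta(x,Jy)$. Then $Q$ is symmetric, $\Omega$ is alternating, and together they determine $\beta$.

The first equations in~\eqref{eq-diagonal} show that $Q(f_4,f_4)$ and $Q(\eta_4,\eta_4)$ both equal the trace of $Q$, and the last shows that they vanish. Thus $Q(f_a,f_a) = Q(\eta_c,\eta_c) = 0$ for all $a$ and $c$. In terms of $Q_{ab} = Q(f_a,f_b)$, it follows that
\begin{equation*}
Q_{12} + Q_{34} = Q_{13} + Q_{24} = Q_{14} + Q_{23} = 0.
\end{equation*}
The cases $j = 2,3$ of~\eqref{eq-chain} give $Q_{12} = Q_{13} + Q_{23} = 0$. Hence for some $b \in \bR$,
\begin{equation*}
Q(x,y) = b\bigl( (x_1 - x_2)(y_3 + y_4) + (x_3 + x_4)(y_1 - y_2) \bigr).
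\end{equation*}

Put $u = f_1 + f_2 + f_3$. The cases $j = 4,5,6$ of~\eqref{eq-chain} and the first equation of~\eqref{eq-end} now read
\begin{equation*}
\Omega(u,\eta_1) = 0, \qquad \Omega(u,\eta_2) = -b, \qquad \Omega(u,\eta_3) = -b, \qquad \Omega(u,\eta_4) = -2b.
\end{equation*}
Since $2u = 3\eta_1 + \eta_2 - \eta_3 - \eta_4$, we get $0 = \Omega(u,u) = b$. So $Q = 0$ and $\Omega(u,-) = 0$.

By the other two equations of~\eqref{eq-end}, the functional $\Omega(f_4,-)$ kills $\eta_1 + \eta_2 + \eta_3 = \tfrac12(1,-1,3,1)$ and $\eta_4$. It also kills $u$ and $f_4$. These four vectors form a basis, so $\Omega(f_4,-) = 0$. Thus $\Omega$ comes from an alternating form on the plane $\bR^4/\langle u, f_4 \rangle$, and is unique up to a scalar.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition-gaussian}]
By Lemma~\ref{lemma-tree}, we need a labeled tree for which $\dim R = n$ and the forms $|r_e|^2$ span a space of dimension $2n+7$. Lemma~\ref{lemma-fifteen} provides one for $n = 4$.

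Given such a tree for $n$, with $2n+7$ edges, replace the leaf $1$ by a trivalent vertex carrying two leaves. Keep the involution $\sigma_1$ on one of them, and put a new copy of $\sigma_2$ on the other. Write their coordinates as $r_1 = c_1\alpha_1$ and $r' = c'\alpha_2$. The new space $R'$ contains $R$ as the hyperplane $c' = 0$, and the forms of the old edges restrict on $R$ to the old forms. The span of the new forms also contains $|c'|^2$ and $\re(c_1\overline{c'})$, because $(\alpha_1,\alpha_2) \neq 0$. These two forms vanish on $R$, and they are independent because $c_1$ is nonzero on $R$. So the $2n+9$ forms on $R'$ are independent.
\end{proof}

\subsection{The Eisenstein family}
In this subsection $K = \bQ(\sqrt{-3})$, $\zeta = e^{2\pi i/3}$, and $\lambda = e^{\pi i/3}$.

\begin{proposition}
\label{proposition-eisenstein}
There are a finite group $G$, a representation $V$ over $K$, and a family of smooth $G$-curves whose Prym varieties have signature $(1,10)$, and whose period map is submersive at some point.
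\end{proposition}

Let $V = K^4$, with its standard Hermitian form and basis $e_1, \dots, e_4$. The vectors
\begin{equation*}
f_1 = (0,1,1,1), \quad f_2 = (1,0,1,-1), \quad f_3 = (1,-1,0,1), \quad f_4 = (1,1,-1,0)
\end{equation*}
form a second orthogonal basis. For $\alpha \neq 0$, let $s_{\alpha}$ be the reflection which multiplies $\alpha$ by $\zeta$ and fixes $\alpha^{\perp}$. The vectors $\sqrt{-3}\,e_j$ and $f_j$ have norm $3$, and their inner products lie in $\sqrt{-3}\,\bZ[\zeta]$. So their reflections preserve the $\bZ[\zeta]$-lattice they span. These reflections and the scalar $\lambda$ therefore generate a finite group $G$.

Let $s_1, \dots, s_{11}$ be the reflections in the vectors
\begin{equation}
\label{eq-sequence}
e_1,\ e_1,\ e_1,\ f_2,\ f_3,\ f_4,\ e_1,\ e_2,\ e_3,\ e_4,\ f_1,
\end{equation}
and set $\gamma_k = \lambda s_1 \cdots s_k$.

\begin{lemma}
\label{lemma-no-invariants}
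We have $\gamma_{11} = \lambda^{-1}$, and $\gamma_k$ fixes no nonzero vector for $3 \leq k \leq 11$.
\end{lemma}

\begin{proof}
We have $s_1s_2s_3 = 1$, and the product of the reflections in an orthogonal basis is $\zeta$. So $\gamma_{11} = \lambda\zeta^2 = \lambda^{-1}$. For $3 \leq k \leq 6$, each eigenvalue of $\gamma_k$ is $\lambda$ or $\lambda\zeta = -1$. For $7 \leq k \leq 10$, we have $\gamma_k = -s_{f_1}^{-1}D$, where $D$ is diagonal with entries in $\{1,\zeta\}$. A fixed unit vector $v$ would satisfy $\langle Dv, v \rangle + \langle s_{f_1}v, v \rangle = 0$. This is impossible, since both terms lie on the segment from $1$ to $\zeta$.
\end{proof}

For $3 \leq k \leq 11$, let $T_k$ be the universal cover of the space of tuples of distinct points $(x,t_1,\dots,t_k)$ in $\bC$. It carries a family of $G$-covers of $\bP^1$, possibly disconnected, with monodromy
\begin{equation*}
(\lambda, s_1, \dots, s_k, \gamma_k^{-1}) \quad \text{at} \quad (x, t_1, \dots, t_k, \infty).
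\end{equation*}
Let $M_k$ be the flat bundle on $T_k$ with fibers $M(C,V_{\bC})$.

If a unitary matrix $g$ has eigenvalues $e^{2\pi i\theta_a}$ with $0 \leq \theta_a < 1$, put $\age(g) = \sum_a \theta_a$. Consider a cover of $\bP^1$ whose local monodromies $g_j$ have no common nonzero fixed vector in $V$. The Chevalley--Weil formula \cite{CW} says that the two Hodge numbers of $M(C,V_{\bC})$ are, in some order,
\begin{equation*}
\textstyle \sum_j \age(g_j) - \dim V \quad \text{and} \quad \sum_j \age(g_j^{-1}) - \dim V.
\end{equation*}
By Lemma~\ref{lemma-no-invariants}, $M_k$ thus has rank $k$. Its Hodge numbers are $1$ and $2$ for $k = 3$, and they are $1$ and $10$ for $k = 11$. Conjugating the $K$-action if necessary, we assume that $M_{11}^{1,0}$ has rank one.

\begin{lemma}
\label{lemma-nondegenerate}
Let $k \geq 4$ and assume $M_k^{1,0} \neq 0$. Then there is no nonempty open subset of $T_k$ on which $M_k^{1,0}$ lies in a proper flat subbundle.
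\end{lemma}

\begin{proof}
Otherwise this holds on all of $T_k$, by analytic continuation. Let $V_k \subset V_{\bC}$ be the span of the first $k$ vectors in~\eqref{eq-sequence}. Each vector after the first is nonorthogonal to an earlier one, so $s_1, \dots, s_k$ act irreducibly on $V_k$. For fixed $t_1, \dots, t_k$, they define an irreducible local system $F$ of rank at least two on $U = \bC \setminus \{t_1,\dots,t_k\}$.

The summand $V_k^{\perp}$ is ramified only at $x$ and $\infty$, and contributes nothing to $M_k$. So as $x$ varies in $U$, the fibers of $M_k$ are the groups
\begin{equation*}
\rH^1(\bP^1, j_*(F \otimes \mathcal{K}_x)),
\end{equation*}
where $j \colon U \setminus \{x\} \to \bP^1$ is the inclusion and $\mathcal{K}_x$ is the rank one local system on $\bC \setminus \{x\}$ with monodromy $\lambda$. These groups form a complex variation of Hodge structure on $U$, whose local system is the middle convolution of $F$. By Katz \cite[Corollary~2.8.5 and Theorem~2.9.8]{katz}, the middle convolution of an irreducible local system of rank at least two is irreducible. On the other hand, the smallest flat subbundle containing $M_k^{1,0}$ on the universal cover of $U$ is invariant under monodromy, nonzero, and proper. This is a contradiction.
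\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition-eisenstein}]
For $k \geq 4$, let $C'$ be a member of the family over $T_{k-1}$, and let $C''$ be the $G$-cover of $\bP^1$ with three branch points and monodromy $(\gamma_{k-1}, s_k, \gamma_k^{-1})$. Glue the fiber of $C'$ over $\infty$ to the fiber of $C''$ over its first branch point. This gives a $G$-curve with one orbit of nodes. Let $\Delta$ be its deformation space, and let $\Delta_0 \subset \Delta$ be the smooth divisor where the nodes persist. The smooth fibers over $\Delta$ are members of the family over $T_k$.

By Lemma~\ref{lemma-no-invariants}, we may apply Lemma~\ref{lemma-extension}. So $M_k$ extends over $\Delta$, and along $\Delta_0$ it has a flat decomposition
\begin{equation}
\label{eq-decomposition}
M_k = M_{k-1} \oplus M(C'',V_{\bC})
\end{equation}
which is compatible with Hodge types. In particular, the rank of $M_k^{1,0}$ is nondecreasing in $k$. It is positive for $k = 3$ and equal to one for $k = 11$, so it is one for all $k$. The period map $\varphi_k$ of $M_k$ therefore takes values in a ball of dimension $k-1$ in $\bP(M_k)$.

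We show by induction that $\varphi_k$ is submersive at some point. For $k = 3$, only the line $\bC e_1$ contributes to $M_3$. The dual of the derivative is then multiplication by a single eigenform, which is nonzero on every component of the corresponding cyclic cover. It is therefore injective.

For $k \geq 4$, choose $C'$ at a point where $\varphi_{k-1}$ is submersive. By~\eqref{eq-decomposition}, the extended period map sends $\Delta_0$ into the hyperplane $\bP(M_{k-1})$, with rank $k-2$ at the origin. Suppose that $\varphi_k$ is nowhere submersive. Then the extended map has constant rank $k-2$ near the origin of $\Delta$. So it maps a neighborhood of the origin onto a connected manifold of dimension $k-2$. This manifold contains an open subset of the hyperplane, and hence lies in the hyperplane. This contradicts Lemma~\ref{lemma-nondegenerate}.
\end{proof}

\section{Proofs of the main theorems}
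\label{section-proofs}

\begin{proof}[Proof of Theorem~\ref{theorem-gaussian}]
Let $H$ be the split Hermitian space of dimension $2n$, and let $\Sigma \subset \cD(H)$ be the set where the Weil classes are algebraic. By Theorem~\ref{theorem-determinant}, $\Sigma$ contains the periods of the family in Proposition~\ref{proposition-gaussian}. So it contains a locally closed complex submanifold $Z_0$ of dimension $2n+7$.

The image of $\Sigma$ in $S$ is a countable union of irreducible closed subvarieties. By Baire's theorem, one of them has dimension at least $2n+7$. Let $Z$ be an irreducible closed subvariety of it of dimension $2n+7$.

Now let $n = 4$. The Hodge group of any $A_z$ lies in $\SU(H)$, since it fixes the Weil classes. Lemma~\ref{lemma-generic}, applied to a component of the preimage of the smooth locus of $Z$, gives equality for very general $z$. Then Lemma~\ref{lemma-powers} completes the proof of~\eqref{gaussian-powers}.

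For~\eqref{gaussian-curves}, it suffices to show that $\Sigma$ meets every embedded holomorphic disc in $\cD(H)$. The group $\mathrm{U}(4,4)$ acts transitively on $\cD(H)$, and the stabilizer of a point acts irreducibly on the tangent space. So some translate $gZ_0$ meets the disc transversally. This is an open condition on $g$. The rational unitary group of $H$ is dense in $\mathrm{U}(4,4)$ by the Cayley transform, so we may take $g$ rational. Rational elements act by $K$-linear isogenies and thus preserve $\Sigma$. Hence $gZ_0 \subset \Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-eisenstein}]
Let $C_t$ be the family of Proposition~\ref{proposition-eisenstein}, restricted to a polydisc on which the period map to $\cD(H)$ is submersive. Write $M_t = M(C_t,V_{\bC})$. Lines defined over $K$ are dense in $\cD(H)$, so we may choose $t_0$ such that $M_{t_0}^{1,0}$ is defined over $K$. Then the Hodge structure on $H$ at $t_0$ is a sum of Hodge structures of dimension one over $K$. In particular, $A(C_{t_0},V)$ is $K$-linearly isogenous to a product of elliptic curves.

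Let $\overline{C}$ be the curve $C_{t_0}$ with the conjugate complex structure. Its Prym variety is again isogenous to such a product, and it has signature $(10,1)$. Thus
\begin{equation*}
M(\overline{C},V_{\bC}) \cong \ell^{\oplus 10} \oplus \overline{\ell} \cong \ell^{\oplus 9} \oplus \rH^1(E,\bC).
\end{equation*}
For every $t$, the $G$-curve $C_t \sqcup \overline{C}$ is balanced, because conjugating the complex structure inverts the characters on the tangent lines. By Theorem~\ref{theorem-determinant} and Lemma~\ref{lemma-formal}\eqref{formal-cancel}, the line $\det(M_t \oplus \ell^{\oplus 9})$ is algebraic. By Lemma~\ref{lemma-spreading}, the same holds at every point of $\cD(H)$.

Now let $A$ be any abelian variety of signature $(1,10)$. By Landherr's theorem, a Hermitian space over $K$ is determined by its signature and its discriminant in $\bQ^{\times}/\mathrm{Nm}(K^{\times})$. In dimension $11$, scaling the form by a positive rational number $c$ multiplies the discriminant by $c$. So after rescaling the polarization, $\rH^1(A,\bQ)$ is isometric to $H$. Then $A$ is $K$-linearly isogenous to a fiber over $\cD(H)$, which proves the first claim. The second follows from Lemmas~\ref{lemma-generic} and~\ref{lemma-powers}.
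\end{proof}

\begin{thebibliography}{99}

\bibitem{ACV} D.~Abramovich, A.~Corti, and A.~Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra \textbf{31} (2003), 3547--3618.

\bibitem{ADFIO} V.~Alexeev, R.~Donagi, G.~Farkas, E.~Izadi, and A.~Ortega, \emph{The uniformization of the moduli space of principally polarized abelian $6$-folds}, J. Reine Angew. Math. \textbf{761} (2020), 163--217.

\bibitem{ACT} D.~Allcock, J.~Carlson, and D.~Toledo, \emph{The moduli space of cubic threefolds as a ball quotient}, Mem. Amer. Math. Soc. \textbf{209} (2011), no.~985.

\bibitem{CW} C.~Chevalley and A.~Weil, \emph{\"Uber das Verhalten der Integrale 1.~Gattung bei Automorphismen des Funktionenk\"orpers}, Abh. Math. Sem. Univ. Hamburg \textbf{10} (1934), 358--361.

\bibitem{deligne} P.~Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Modular functions of one variable II, Lecture Notes in Math., vol.~349, Springer, 1973, 501--597.

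\bibitem{DM} P.~Deligne and G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

\bibitem{vangeemen} B.~van Geemen, \emph{An introduction to the Hodge conjecture for abelian varieties}, Algebraic cycles and Hodge theory, Lecture Notes in Math., vol.~1594, Springer, 1994, 233--252.

\bibitem{kanev} V.~Kanev, \emph{Spectral curves, simple Lie algebras, and Prym--Tjurin varieties}, Theta functions, Bowdoin 1987, Proc. Sympos. Pure Math., vol.~49, Amer. Math. Soc., 1989, 627--645.

\bibitem{katz} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Stud., vol.~139, Princeton Univ. Press, 1996.

\bibitem{koike} K.~Koike, \emph{Algebraicity of some Weil Hodge classes}, Canad. Math. Bull. \textbf{47} (2004), 566--572.

\bibitem{lieberman} D.~Lieberman, \emph{Numerical and homological equivalence of algebraic cycles on Hodge manifolds}, Amer. J. Math. \textbf{90} (1968), 366--374.

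\bibitem{markman} E.~Markman, \emph{Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds}, arXiv:2502.03415.

\bibitem{openai-CM} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{openai-covers} OpenAI, \emph{Abelian covers, Gale correspondences, and the Hodge conjecture for powers}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{openai-eightfolds} OpenAI, \emph{Algebraicity of Weil classes on split abelian eightfolds}, preprint, 2026, withdrawn.

\bibitem{schmid} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem{schoen} C.~Schoen, \emph{Hodge classes on self-products of a variety with an automorphism}, Compositio Math. \textbf{65} (1988), 3--32.

\bibitem{schoen-addendum} C.~Schoen, \emph{Addendum to: Hodge classes on self-products of a variety with an automorphism}, Compositio Math. \textbf{114} (1998), 329--336.

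\bibitem{weil} A.~Weil, \emph{Abelian varieties and the Hodge ring}, Collected papers, vol.~III, Springer, 1980, 421--429.

\bibitem{xie} Y.~Xie, \emph{What the machine invented: mining new mathematical instruments from OpenAI's October 2026 release of AI-generated mathematics}, arXiv:2610.17090.

\end{thebibliography}

\end{document}
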